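\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newenvironment{Proof}[1][Proof.]{\par\noindent\textbf{#1}}{\nobreak\leavevmode\hfill$\Box$\par\bigskip}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Fact}{Fact}

\newcommand\IP{{\mathsf{IP}}}
\newcommand\Maj{{\mathsf{Maj}}}
\newcommand\poly{{\mathsf{poly}}}
\newcommand\rank{{\mathsf{rank}}}
\newcommand\R{{\mathbb{R}}}
\newcommand\E{{\mathbb{E}}}
\newcommand\mcP{{\mathcal{P}}}

\begin{document}
\title{On the QMA Hierarchy in Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove lower bounds for communication protocols in which quantum Merlin-Arthur proofs are nested. On level $d$ of the resulting hierarchy, Inner Product has complexity $n^{\Theta(1/d)}$. The lower bound allows shared entanglement and superposition queries to promise oracles, and it holds on average, even for exponentially small advantage. Hence the communication classes PP and $\oplus$P are not contained in the QMA hierarchy, and there is an algebraic oracle relative to which the same is true for Turing machines. Polynomial lower bounds were previously known for the first level and, by very recent work, for the classical polynomial hierarchy. We simulate every level by a matrix-valued function of low rank, which acts on exponentially many totally mixed proofs. We then show that the Walsh-Hadamard matrix is rigid against such functions, however large their matrices are. This last step uses a recent theorem of OpenAI on planar tensor networks.
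\end{abstract}

\section{Introduction}

Babai, Frankl and Simon \cite{bfs} introduced communication versions of the polynomial hierarchy PH and of PSPACE in 1986. Separating the two took forty years. Razborov \cite{razborov:rigid} reduced the problem to matrix rigidity, and in 2026 Cao, Qi and Wang \cite{cqw} and Kominers and Thaler \cite{kt} proved the required rigidity of the Walsh-Hadamard matrix, using OpenAI's geometry of tensors (see \cite{openai}). So the function $\IP$, the inner product modulo 2, lies outside PH. Wunderlich \cite{wunderlich} extended this to the larger class BP$\cdot$PP, with a lower bound of $\Omega(n^{1/4})$.

Much less is known when the proofs are quantum. QMA communication was studied by Raz and Shpilka \cite{rs}, and Klauck \cite{klauck} showed that $\IP$ has QMA complexity $\Omega(\sqrt n)$. Giving the verifier an oracle for QMA, and iterating, yields the {\em QMA hierarchy}
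\[\mathrm{QMAH}=\mathrm{QMA}\cup\mathrm{QMA}^{\mathrm{QMA}}\cup\mathrm{QMA}^{\mathrm{QMA}^{\mathrm{QMA}}}\cup\cdots.\]
It contains PH, as well as the class P$^{\mathrm{QMA}}$, which arises in the study of ground states \cite{ambainis}. Aaronson, Ingram and Kretschmer \cite{aik} proved that PP is not contained in QMAH relative to a random oracle. Their proof uses random restrictions, which need not simplify a protocol whose players can preprocess their inputs. Discrepancy and sign-rank do not help either, since they already fail for PH \cite{rsh}. To our knowledge no superlogarithmic communication lower bound for an explicit function was known for the second level of QMAH, or even for P$^{\mathrm{QMA}}$.

The new rigidity bounds do not apply directly. To approximate an existential quantifier by a probabilistic polynomial one hashes the witnesses until few remain \cite{vv,razborov:circ,smolensky}. No such isolation is known for quantum witnesses \cite{abbs}, and it is impossible relative to a quantum oracle \cite{ahhn}. In particular we do not know whether QMAH is contained in BP$\cdot$PP.

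Our main result is that $\IP$ needs cost $n^{1/(32d)}$ on level $d$ of the QMA hierarchy, for all $d\le\log n/(33\log\log n)$. Cost $\lceil n^{1/d}\rceil$ suffices, so the exponent is right up to a constant factor, which we have not optimized. Thus $\Theta(\log n/\log\log n)$ levels are necessary and sufficient for polylogarithmic cost. The lower bound also holds for PP protocols with a QMAH oracle. As consequences, Majority is outside QMAH, and the oracle separation of \cite{aik} can be achieved with an algebraic oracle in the sense of Aaronson and Wigderson \cite{aw}.

The proof has two parts. The first is a simulation. It is a standard step to replace a quantum proof by the totally mixed state, see \cite{mw}, and \cite{klauck} for communication. This leaves an exponentially small acceptance probability, which is of no use to a verifier on the next level. We therefore take exponentially many totally mixed proofs. Each of them samples a random eigenvalue of the acceptance operator, and we do the hashing among these samples. Samples that lie close to the acceptance threshold are handled by random thresholds. A random threshold also appears in \cite{abbs}; ours are independent and geometrically distributed, which makes the failure probability exponentially small. The result is a function of low rank whose values are huge matrices, and most eigenvalues of these matrices are close to the right answer.

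The second part is a rigidity bound for such functions that does not depend on the size of the matrices. For scalar functions, the two networks in our proof and the reduction to a swap are taken from earlier work \cite{cqw,kt,wunderlich}. What we add is a way to route the register of totally mixed proofs so that its cost cancels exactly. The register is borrowed in an arbitrary state and returned, much as in catalytic computation \cite{catalytic}. Apart from standard tools we rely on one result, Fact \ref{geo}. It comes from the recent preprints \cite{openai,wunderlich}, and we use it as a black box.

\section{Definitions and Preliminaries}

Logarithms are binary, and $\|\cdot\|$ is the operator norm. Alice has $x\in\{0,1\}^n$ and Bob has $y\in\{0,1\}^n$. We write $\IP_n(x,y)=x\cdot y\bmod 2$ and $\chi(x,y)=(-1)^{x\cdot y}$.

\subsection{The QMA Hierarchy}

\begin{Def}
A {\em verifier} of cost $c$ is a quantum protocol in which Alice and Bob may share any finite-dimensional state that is independent of the inputs. Alice receives a proof on at most $c$ qubits. In an order fixed in advance, the players exchange at most $c$ qubits and make at most $c$ queries to a string $O\in\{0,1\}^{2^c}$. A query is the map $|j,b\rangle\mapsto|j,b\oplus O_j\rangle$, applied by one of the players. Finally Alice accepts or rejects. The {\em acceptance operator} $H_O(x,y)$ is the Hermitian matrix for which the proof $\psi$ is accepted with probability $\langle\psi|H_O(x,y)|\psi\rangle$.
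\end{Def}

\begin{Def}
A {\em level $1$ protocol} of cost $c$ is a verifier of cost $c$ that makes no queries. A {\em level $d$ protocol} $\Pi$ of cost $c$ consists of a verifier of cost $c$ and of $2^c$ level $d-1$ protocols $\Pi_j$ of cost $c$.

The value $\Pi(x,y)\in\{0,1,*\}$ is defined recursively. A string $O$ is {\em legal} for $x,y$ if $O_j=\Pi_j(x,y)$ whenever $\Pi_j(x,y)\neq *$. We set $\Pi(x,y)=1$ if $\|H_O(x,y)\|\ge2/3$ for all legal $O$, and $\Pi(x,y)=0$ if $\|H_O(x,y)\|\le1/3$ for all legal $O$. Otherwise $\Pi(x,y)=*$.

$QMA_d(f)$ is the least cost of a level $d$ protocol that agrees with $f$ wherever $f$ is defined. The communication class QMAH consists of the problems with $QMA_d(f)\le\poly\log n$ for some constant $d$.
\end{Def}

The oracles are thus promise problems, and the proof may depend on how queries outside the promise are answered. Each $\Pi_j$ may start with arbitrary local computation. So the definition covers oracle queries that the players compute from their inputs and a classical transcript, as in \cite{bfs}. A protocol of cost $c$ can be padded to any larger cost.

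\begin{Def}
An {\em oracle protocol over level $d$} is a level $d+1$ protocol whose top verifier receives no proof. For a total function $f$ let $s(x,y)$ be the minimum, over legal $O$, of the probability that it outputs $f(x,y)$. Its {\em advantage} for $f$ is $\E[s(x,y)]-1/2$, where $x,y$ are uniform.
\end{Def}

A level $d$ protocol for $f$ gives an oracle protocol with advantage $1/2$, by making one query. A PP protocol of cost $c$ with a level $d$ oracle has advantage at least $2^{-c}$.

\subsection{Standard Tools}

The first fact is the hybrid argument of \cite{bbbv}.

\begin{Fact}\label{hybrid}
Fix a verifier (in unitary form), its inputs and a proof. Let $m_{t,j}$ be the squared amplitude of index $j$ in query $t$ of the run with oracle $O$. The acceptance probabilities with $O$ and with $O'$ differ by at most $2\sum_t\big(\sum_{j:O_j\ne O'_j}m_{t,j}\big)^{1/2}$.
\end{Fact}

The second follows from the Johnson-Lindenstrauss lemma \cite{jl}.

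\begin{Fact}\label{jl}
Let $\alpha(x),\beta(y)$ be real vectors of norm at most $1$, and $0<\xi<1$. The matrix $\langle\alpha(x),\beta(y)\rangle$ is entrywise within $\xi$ of a matrix of rank $O(n/\xi^2)$.
\end{Fact}

The third follows by composing a Jackson approximation of degree $O(1/\gamma)$ with the majority polynomial, see e.g.~\cite{dgjsv}.

\begin{Fact}\label{step}
For $0<\gamma,\tau<1/2$ there is a real polynomial of degree $O(\log(1/\tau)/\gamma)$ that maps $[-2,2]$ into $[0,1]$, is at most $\tau$ on $[-2,0]$, and is at least $1-\tau$ on $[\gamma,2]$. We call it a $(\gamma,\tau)$-step.
\end{Fact}

\subsection{Planar Networks}

We consider tensors whose factors are placed at finitely many {\em sites} in the Euclidean plane. Factors at the same site are grouped together.

\begin{Def}
A {\em wire} of dimension $D$ between sites $u$ and $v$ is the tensor $\sum_{i=1}^De_i\otimes e_i$, with one factor at $u$ and one at $v$. Its {\em cost} is $|u-v|\log D$. A {\em network} consists of finitely many wires and, at each site, a real linear map that is applied to all wire ends at that site. It {\em produces} the resulting tensor, and its cost is the total cost of its wires.
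\end{Def}

A matrix is a tensor with input factors and output factors. Suppose that the outputs of one network lie at the same sites as the inputs of another. Then their union produces the matrix product, since the contraction is local.

Fix a rectangle of height $3$ and width $0<w\le1$. The {\em swap} $Y_\ell$ is the matrix $|x,y\rangle\mapsto|y,x\rangle$ on two registers of $\ell$ bits, with its inputs at the upper corners and its outputs at the lower corners. It consists of two diagonal wires, of total cost $2\ell\sqrt{9+w^2}$.

The following is due to OpenAI \cite{openai}. We quote it from \cite[Section 3]{wunderlich}. Item 3 is the case $G=0$ of Lemma 3.1 there, which is derived from Theorems 5.8 and 8.1 of \cite{openai}.

\begin{Fact}\label{geo}
There is a function $\mcP$ on placed tensors, with values in $\R\cup\{-\infty\}$, such that:
\begin{enumerate}
\item The value of a wire is its cost, and $\mcP(T\otimes T')\le\mcP(T)+\mcP(T')$. Linear maps at the sites do not increase the value, and one-dimensional factors do not affect it.
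\item For tensors $T_1,\ldots,T_z$ of the same format at the corners of the rectangle, $\mcP(\sum_iT_i)\le\max_i\mcP(T_i)+(3+w)\log z$.
\item If $\ell\ge1$, all entries of $X$ lie in $2^{-6\ell}\mathbb Z$, and $\|X-Y_\ell\|_F\le\|Y_\ell\|_F/64$, then $\mcP(X)\ge2\ell\sqrt{9+w^2}-32$.
\end{enumerate}
\end{Fact}

We need a version without the condition on the entries.

\begin{Lem}\label{swap}
Let $X$ be a sum of $z$ matrices, each placed like $Y_\ell$ and produced by a network of cost at most $K$. If $\|X-Y_\ell\|\le1/100$, then $K+(3+w)\log z\ge2\ell\sqrt{9+w^2}-32$.
\end{Lem}

\begin{Proof}
We have $\|X-Y_\ell\|_F\le2^\ell/100=\|Y_\ell\|_F/100$. Perturb the local maps so that their coefficients become dyadic rationals. This leaves the costs unchanged. A small enough perturbation gives a matrix $X'$ with $\|X'-Y_\ell\|_F\le\|Y_\ell\|_F/64$ and with entries in $2^{-b}\mathbb Z$ for some $b\ge1$. Now $X'\otimes Y_b$ satisfies the hypothesis of item 3 for $Y_{\ell+b}=Y_\ell\otimes Y_b$. By items 1 and 2,
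\[2(\ell+b)\sqrt{9+w^2}-32\le\mcP(X'\otimes Y_b)\le K+(3+w)\log z+2b\sqrt{9+w^2}.\]
\end{Proof}

\section{A Rigidity Bound for Matrix-valued Functions}

In this section we introduce the measure through which our lower bound goes, and show that it is large for Inner Product.

\subsection{Spectral Rank}

A {\em random function} $Z$ assigns a real random variable $Z(x,y)$ to each input. Only the distribution at each single input matters. A {\em random eigenvalue} of a symmetric matrix is a uniformly chosen one, counted with multiplicity.

\begin{Def}
A random function $Z$ has {\em spectral rank} at most $r$ if for some $m\ge0$ there are real $2^m\times2^m$ matrices $A_t$ and real functions $a_t,b_t$ such that, for all $x,y$, the matrix
\[P(x,y)=\sum_{t=1}^ra_t(x)b_t(y)A_t\]
is symmetric and $Z(x,y)$ is distributed as a random eigenvalue of $P(x,y)$.
\end{Def}

There is no bound on $m$. For $m=0$ we get the ordinary rank. A finite distribution that has dyadic probabilities and does not depend on $x,y$ has spectral rank at most $1$.

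\begin{Lem}\label{closure}
Let $Z_1,\ldots,Z_M$ have spectral rank at most $r$, where $r\ge1$. Let
\begin{equation}\label{form}
G(x,y;q)=\sum_{s=1}^Ra_s(x)b_s(y)\,m_s(q)\,B_s,
\end{equation}
where the $m_s$ are monomials of degree at most $\Delta$ in $q_1,\ldots,q_M$, and the $B_s$ are real symmetric matrices whose common order is a power of two. Draw the $q_j$ independently from $Z_j(x,y)$, and then draw a random eigenvalue of $G(x,y;q)$. This random function has spectral rank at most $Rr^\Delta$.
\end{Lem}

\begin{Proof}
Let $P_j(x,y)$ represent $Z_j$, and let these matrices act on different factors of a tensor product. They commute, so $\sum_sa_s(x)b_s(y)\,B_s\otimes m_s(P_1(x,y),\ldots,P_M(x,y))$ is symmetric. In a product eigenbasis of the $P_j(x,y)$ it is block diagonal, with one block $G(x,y;q)$ for each tuple $q$ of eigenvalues. Hence its random eigenvalue has the required distribution. Each monomial expands into at most $r^\Delta$ terms of the form $a(x)b(y)A$.
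\end{Proof}

In particular, a polynomial of degree $\Delta$ in independent samples of $Z_1,\ldots,Z_M$ has spectral rank at most $((M+1)r)^\Delta$. A linear combination of such samples has spectral rank at most $Mr$.

\subsection{The Spectral Rank of Inner Product}

\begin{Thm}\label{rigid}
Let $n\ge196$, and let $Z$ have spectral rank at most $r$. Suppose that for uniform $x,y$
\[\Pr\big[\,|Z(x,y)-\chi(x,y)|>1/400\,\big]\le2^{-3600}.\]
Then $\log r\ge\sqrt n/3$.
\end{Thm}

\begin{Proof}
Let $P(x,y)$, of order $2^m$, represent $Z$. We work on three registers, of dimensions $2^n$, $2^n$ and $2^m$. Let $L$ and $D$ be block diagonal, with blocks $P(x,y)$ and $\chi(x,y)I$ respectively. Let $\Gamma$ project, in each block, onto the eigenvectors of $P(x,y)$ whose eigenvalue is more than $1/400$ away from $\chi(x,y)$. With $S=(D-L)\Gamma$ we get
\[\|L+S-D\|\le1/400,\qquad\rank(S)\le2^{2n+m-3600}.\]

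Set $w=14/\sqrt n$ and $h=\sqrt{1+w^2/9}$, so that $1+w^2/19\le h\le1+w^2/18$. Cut the rectangle into three horizontal strips of height $1$. Its diagonal from the upper left to the lower right corner has length $h$ within each strip.

In a strip we put the inputs of a matrix on the upper edge and its outputs on the lower edge. The first register lies at the left end of the edge and the second at the right end. The third register lies at the point where the {\em diagonal} meets the edge. We claim that in each strip both $L$ and $S$ are produced by networks of cost at most
\[K_0=2n+mh+w\log r.\]

For $L$, carry the first two registers down the sides and the third along the diagonal. This costs $2n+mh$. On the upper edge, join the site of the third register to both ends by wires of dimension $r$, which costs $w\log r$. On label $t$ the left site multiplies by $a_t(x)$, and the right site multiplies by $b_t(y)$. The middle site forces its two labels to be equal and applies $A_t$. This produces $L$.

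For $S\ne0$, write $S=S_2S_1$, where the inner dimension is $\rank(S)$. Let $u,v$ divide the piece of the diagonal into thirds, with $u$ above $v$. Carry all three inputs to $u$ and apply $S_1$. Carry the result to $v$, apply $S_2$, and carry the three outputs to their sites. Each of the four wires of dimension $2^n$ has length at most $\sqrt{1/9+w^2}\le1/3+3w^2/2$. So the cost is at most
\[4n\Big(\frac13+\frac{3w^2}2\Big)+\frac{2mh}3+\frac h3(2n+m-3600)\le2n+mh+\Big(6+\frac1{27}\Big)nw^2-1200.\]
This is less than $K_0$, because $nw^2=196$. The claim follows.

Let $W$ be the orthogonal Walsh-Hadamard matrix of order $2^n$. Put $V_1=V_3=I\otimes W\otimes I$ and $V_2=W\otimes I\otimes I$. Then $V_1DV_1$ adds the first register to the second modulo 2, and $V_2DV_2$ adds the second to the first. The three matrices $V_iDV_i$, applied in turn, act as
\[(x,y)\mapsto(x,x+y)\mapsto(y,x+y)\mapsto(y,x),\]
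and they leave the third register unchanged. That register enters at the upper left corner and leaves at the lower right corner, together with $x$. Hence, after adding a wire of dimension $2^m$ on the other diagonal, their product is exactly $Y_{n+m}$.

Now put $V_i(L+S)V_i$ into strip $i$ instead, and keep the added wire. The resulting matrix $X$ satisfies $\|X-Y_{n+m}\|\le(1+1/400)^3-1<1/100$. The $V_i$ are local maps. So, expanding the product, $X$ is a sum of at most $8$ matrices produced at cost at most $3K_0+3mh$. Lemma \ref{swap} gives
\[6n+6mh+3w\log r+12\ge6(n+m)h-32.\]
The terms containing $m$ cancel. We are left with $3w\log r\ge6nw^2/19-44>17$, and so $\log r>17\sqrt n/42$.
\end{Proof}

\section{Simulating the QMA Hierarchy}

In this section we show that the value of a level $d$ protocol is approximated by a random function of small spectral rank. Throughout, $c$ is larger than a suitable absolute constant, and $c\ge\log n$. Let $\delta$ be the largest power of two with $\delta\le10^{-6}c^{-2}$, and let $\eta=2^{-2c}\delta$.

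\begin{Def}
A number $q$ is {\em vague} if $\eta<q<1-\eta$. A distribution on $[0,1]$ is {\em faithful} to $b\in\{0,1,*\}$ if the vague numbers have probability at most $\delta$ and, when $b\ne*$, all of its support is within $\eta$ of $b$.
\end{Def}

\begin{Thm}\label{simul}
There is an absolute constant $C$ for which the following holds. Let $\Pi$ be a level $d$ protocol of cost $c\ge d$. There is a random function $Q$ of spectral rank at most $r$, with
\[\log r\le c\,(Cc^{10}d^2)^d,\]
such that every $Q(x,y)$ is within statistical distance $2^{-6cd}$ of a distribution faithful to $\Pi(x,y)$.
\end{Thm}

We state three lemmas, derive the theorem from them, and then prove the lemmas.

For $q\in[0,1]^{2^c}$ let $H(x,y;q)$ be the expectation of $H_O(x,y)$ when the bits $O_j$ are independent with means $q_j$. The {\em real form} of a Hermitian matrix $H$ is $\left(\begin{smallmatrix}\mathrm{Re}\,H&-\mathrm{Im}\,H\\ \mathrm{Im}\,H&\mathrm{Re}\,H\end{smallmatrix}\right)$. It is symmetric, and its eigenvalues are those of $H$, each taken twice.

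\begin{Lem}\label{expand}
For every verifier of cost $c$ there is a $G$ of the form (\ref{form}), with $R\le2^{O(c^2)}$, $\Delta\le2c$ and order at most $2^{c+1}$, that is within $2^{-c}/100$ in operator norm of the real form of $H(x,y;q)$ for all $x,y$ and all $q\in[0,1]^{2^c}$.
\end{Lem}

The next lemma describes what a single totally mixed proof achieves.

\begin{Lem}\label{trial}
Let $G$ belong to the top verifier of a protocol $\Pi$ of cost $c$, and fix $x,y$. Draw the $q_j$ independently from distributions faithful to $\Pi_j(x,y)$, and let $p$ be a random eigenvalue of $G(x,y;q)$. Then $p\in[-1,2]$, and
\begin{enumerate}
\item if $\Pi(x,y)=0$, then always $p\le0.4$;
\item if $\Pi(x,y)=1$, then $\Pr[p\ge0.6]\ge2^{-c-4}$.
\end{enumerate}
\end{Lem}

The last lemma combines many such samples. It is essential that the result stays bounded also when the promise fails.

\begin{Lem}\label{softor}
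Let $1\le k\le10c^2$ and $M=2^{2c}$. There are a finite distribution $\Theta$ with dyadic probabilities and a polynomial $F(p_1,\ldots,p_M,\theta_1,\ldots,\theta_M)$ of degree $O(k^2c^4)$ with the following property. Let $p$ be any random variable in $[-1,2]$. Let the $p_a$ be copies of $p$ and the $\theta_a$ be samples of $\Theta$, all independent. Then with probability at least $1-2^{-k}$ all of the following hold.
\begin{enumerate}
\item $-0.1\le F\le1.1$.
\item If always $p\le0.4$, then $F\le0.1$.
\item If $\Pr[p\ge0.6]\ge2^{-c-4}$, then $F\ge0.9$.
\end{enumerate}
\end{Lem}

\begin{Proof}[Proof of Theorem \ref{simul}.]
Set $k=10cd$. By induction on $i\le d$ we construct $Q$ for every level $i$ protocol of cost $c$, with spectral rank at most $2^{\rho_i}$ and statistical distance at most $\epsilon_i$. On level 1 there are no queries, so we start from $\rho_0=\epsilon_0=0$.

Let $\Pi$ have level $i$, and let $Q_j$ be the random functions for the $\Pi_j$. A {\em trial} draws the $q_j$ independently from $Q_j(x,y)$ and outputs a random eigenvalue $p$ of $G(x,y;q)$. Run $M$ independent trials and evaluate the polynomial $F$ of Lemma \ref{softor}. Let $\sigma$ be a $(\delta/2,\eta)$-step, draw $\theta$ uniformly from $\{1/4+j\delta/2:0\le j<1/\delta\}$, and output
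\[Q=\sigma(F-\theta).\]

To bound the distance, first replace the samples $q_j$ in all trials by faithful ones. This changes the distribution by at most $M2^c\epsilon_{i-1}$. Lemmas \ref{trial} and \ref{softor} now apply. On the exceptional event of Lemma \ref{softor}, replace $F$ by $\Pi(x,y)$, or by $0$ if $\Pi(x,y)=*$. This changes the distribution by at most $2^{-k}$.

After these changes $Q$ is faithful to $\Pi(x,y)$. Indeed, $Q\in[0,1]$. It is vague only if $0<F-\theta<\delta/2$, and given $F$ this holds for at most one value of $\theta$. Moreover $F\le0.1$ forces $Q\le\eta$, and $F\ge0.9$ forces $Q\ge1-\eta$. So we may take $\epsilon_i=2^{-k}+2^{3c}\epsilon_{i-1}$, which gives $\epsilon_d\le2^{-k+4cd}=2^{-6cd}$.

By Lemmas \ref{closure} and \ref{expand}, the logarithm of the spectral rank of a trial is at most $O(c^2)+2c\rho_{i-1}$. The step $\sigma$ has degree $O(c^3)$. Hence $Q$ is a polynomial of degree $O(k^2c^7)=O(c^9d^2)$ in $2M+1$ independent variables, each of which is a trial or has spectral rank at most $1$. Applying Lemma \ref{closure} again, we may take $\rho_i$ with $c+\rho_i\le Cc^{10}d^2(c+\rho_{i-1})$. This proves the bound on the rank.
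\end{Proof}

\begin{Proof}[Proof of Lemma \ref{expand}.]
We use the usual expansion of a quantum protocol (see e.g.~\cite{ls}). Make the verifier unitary, with one final measurement by Alice, and let $\Psi$ be the initial shared state including all workspace. Sending a qubit is a sum of two products of local contractions. A query equals $I-2\sum_jO_j\,|j\rangle\langle j|\otimes|-\rangle\langle-|$, and the projections in this sum are local.

So the protocol, followed by the projection onto acceptance, is a sum of at most $2^c(2^c+1)^c$ terms. Each term is a tensor product of a contraction depending on $x$ and a contraction depending on $y$, multiplied by at most $c$ factors $-2O_j$. Therefore the $(i,i')$ entry of $H_O(x,y)$ is a sum of $2^{O(c^2)}$ terms
\[\kappa\cdot\prod_{j\in S}O_j\cdot\langle i,\Psi|A(x)\otimes B(y)|i',\Psi\rangle,\]
where $\kappa$ is real, $|\kappa|\le4^c$, $|S|\le2c$, and $A(x),B(y)$ are contractions. Taking expectations replaces $O_j$ by $q_j$.

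The last factor is the inner product of $(A(x)^\dagger\otimes I)|i,\Psi\rangle$ and $(I\otimes B(y))|i',\Psi\rangle$. Its real and imaginary parts are thus inner products of real vectors of norm at most $1$, one depending on $x$ and one on $y$. Replace each of them according to Fact \ref{jl}. For a suitable $\xi=2^{-O(c^2)}$ the total error in operator norm is at most $2^{-c}/100$. As $n\le2^c$, the number of terms remains $2^{O(c^2)}$. Finally symmetrize the coefficient matrices. This does not increase the error, because the real form is symmetric.
\end{Proof}

\begin{Proof}[Proof of Lemma \ref{trial}.]
Write $H(q)=H(x,y;q)$. Its eigenvalues lie in $[0,1]$. By Weyl's inequality, the ordered eigenvalues of $G$ are within $0.01$ of those of the real form of $H(q)$. In particular $p\in[-1,2]$. Given $q$, let $O'$ have independent bits with means $q_j$, so that $H(q)=\E[H_{O'}\mid q]$.

Suppose $\Pi(x,y)=0$. For every $q$ in the support, $O'$ is illegal with probability at most $2^c\eta\le\delta$. Hence $\|H(q)\|\le1/3+\delta$, and $p\le0.4$.

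Suppose $\Pi(x,y)=1$. We round $q$ to a string $O$. Set $O_j=0$ if $q_j\le\eta$, and $O_j=1$ if $q_j\ge1-\eta$. If $q_j$ is vague, set $O_j$ to the value belonging to the more probable of these two events, with ties broken in advance. By faithfulness $O$ is legal, so some proof $\psi$, depending only on $O$, is accepted with probability at least $2/3$ under $O$.

Now condition on $O$. The $q_j$ are independent and $O_j$ depends only on $q_j$. So $q_j$ is vague with conditional probability at most $\delta/((1-\delta)/2)\le3\delta$, and
\[\Pr[O'_j\ne O_j\mid O]\le3\delta+\eta\le4\delta.\]
The numbers $m_{t,j}$ in Fact \ref{hybrid} are fixed by $O$ and $\psi$. That fact and Jensen's inequality give
\[\E\big[\langle\psi|H(q)|\psi\rangle\;\big|\;O\big]\ge2/3-2c\sqrt{4\delta}>0.66.\]
Thus $\E\|H(q)\|>0.66$. Since $\|H(q)\|\le1$, we have $\|H(q)\|\ge0.61$ with probability at least $0.05/0.39>1/8$. In that case one of the at most $2^{c+1}$ eigenvalues of $G$ is at least $0.6$.
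\end{Proof}

\begin{Proof}[Proof of Lemma \ref{softor}.]
Let $J=2c+1$, $\gamma=0.2/J$ and $t_j=0.4+j\gamma$. The distribution $\Theta$ is supported on $t_0,\ldots,t_{J-1}$, with $\Pr[\theta\le t_j]=2^{j+1-J}$. Call an index $a$ {\em active} if $p_a>\theta_a$, and {\em full} if $p_a\ge\theta_a+\gamma$. Let $\pi$ and $\pi'$ be the probabilities of these events. We claim that
\begin{equation}\label{double}
\pi\le2\pi'+1/M.
\end{equation}
To see this, condition on $p_a$. If $p_a\le t_1$, the index is active with probability at most $2^{1-J}=1/M$. If $t_j<p_a\le t_{j+1}$ for some $1\le j<J$, it is active with probability $2^{j+1-J}$ and full with probability at least $2^{j-J}$. If $p_a>t_J$, it is always full.

Put $\kappa=2k+3$, $\Lambda=12\kappa$, $B=2^{3c\Lambda}$ and $\tau=B^{-2c-3}$. Let $\phi$ be a $(\gamma,\tau)$-step, which has degree $O(kc^3)$, and let $g_a=\phi(p_a-\theta_a)\in[0,1]$. For $0\le i\le2c$ define
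\[T_i=\sum_{S\subseteq\{1,\ldots,2^i\},\ |S|\le\Lambda}(-1)^{|S|}\prod_{a\in S}g_a,\qquad\text{and let}\qquad F=1-\prod_{i=0}^{2c}T_i.\]
The degree of $F$ is $O(k^2c^4)$.

For $g\in[0,1]^M$, both $T_i$ and its partial derivatives have absolute value at most $(M+1)^\Lambda\le B$. Obtain $g'$ from $g$ by setting the inactive entries to $0$ and the full entries to $1$. Each entry moves by at most $\tau$, so $T_i$ moves by at most $MB\tau\le B^{-2c-1}$. If at most $\Lambda$ of the first $2^i$ indices are active, then the truncation in $T_i$ has no effect at $g'$. In that case
\begin{equation}\label{close}
\Big|T_i-\prod_{a\le2^i}(1-g'_a)\Big|\le B^{-2c-1}.
\end{equation}
We will also use that a binomial variable with mean at most $2\kappa$ exceeds $\Lambda$ with probability at most $(2e\kappa/\Lambda)^\Lambda\le2^{-\Lambda}$.

First suppose that $M\pi<\kappa$. With probability at least $1-2^{-\Lambda}$ at most $\Lambda$ indices are active in total. Then (\ref{close}) holds for all $i$, so $F$ is within $0.1$ of $[0,1]$. If always $p\le0.4$, then $\pi=0$ and $g'=0$, so $F\le0.1$. The hypothesis of item 3 cannot hold, because it implies $M\pi\ge2^{c-4}\ge\kappa$.

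Now suppose that $M\pi\ge\kappa$, which excludes the hypothesis of item 2. Choose $i\le2c$ with $\kappa\le2^i\pi<2\kappa$. By (\ref{double}), $2^i\pi'\ge(\kappa-1)/2=k+1$. So, except with probability $2^{-\Lambda}+e^{-k-1}\le2^{-k}$, the first $2^i$ indices include at most $\Lambda$ active ones and at least one full one. Then (\ref{close}) gives $|T_i|\le B^{-2c-1}$. The other $2c$ factors are each at most $B$ in absolute value, so $|F-1|\le1/B\le0.1$.
\end{Proof}

\section{The QMA Hierarchy vs.~Counting}

In this section we combine the two preceding theorems and draw the consequences.

\subsection{Inner Product}

\begin{Thm}\label{main}
Let $n$ be sufficiently large and $1\le d\le\log n/(33\log\log n)$. If an oracle protocol over level $d$ has cost $c$ and advantage at least $2^{-c}$ for $\IP_n$, then $c\ge n^{1/(32d)}$. For fixed $d$ we have $c=\Omega(n^{1/(20d+4)})$.
\end{Thm}

\begin{Proof}
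The claimed bounds exceed $\lceil\log n\rceil$, so by padding we may assume $c\ge\log n\ge d$. Take the random functions $Q_j$ of Theorem \ref{simul} for the oracles, and the matrix $G$ of Lemma \ref{expand} for the top verifier. Draw the $q_j$ independently from $Q_j(x,y)$, let $p$ be a random eigenvalue of $G(x,y;q)$, and set $V(x,y)=1-2p$. Define $V^\circ$ in the same way from the nearby faithful distributions. At each input, $V$ and $V^\circ$ have statistical distance at most $2^{c-6cd}$.

Since the top verifier has no proof, $H(x,y;q)$ is a number, namely the acceptance probability with a random oracle string. For faithful $q_j$ this string is illegal with probability at most $2^c\eta=2^{-c}\delta$, and $p$ is within $2^{-c}/100$ of $H(x,y;q)$. Hence $|V^\circ|\le2$, and for uniform $x,y$
\[\mu:=\E\big[\chi(x,y)V^\circ(x,y)\big]\ge2\cdot2^{-c}\,(1-\delta-1/100)\ge2^{-c}.\]

We amplify this correlation with the random self-reduction of \cite{alw}. Let $N=2^{3c}$. For shifts $u_i,v_i\in\{0,1\}^n$ and independent copies $V_i$ of $V$, put
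\[Z(x,y)=\frac1{N\mu}\sum_{i=1}^N(-1)^{u_i\cdot y+x\cdot v_i+u_i\cdot v_i}\,V_i(x+u_i,y+v_i).\]
Define $Z^\circ$ likewise from $V^\circ$. The sign in term $i$ equals $\chi(x,y)\chi(x+u_i,y+v_i)$. So for fixed $x,y$ and uniformly random shifts, $Z^\circ(x,y)$ has mean $\chi(x,y)$ and variance at most $4/(N\mu^2)\le4\cdot2^{-c}$.

By Chebyshev's inequality and averaging we can fix the shifts so that $|Z^\circ-\chi|>1/400$ with probability $O(2^{-c})$ on uniform inputs. Passing from $Z^\circ$ to $Z$ adds at most $N2^{c-6cd}\le2^{-2c}$. Since $c$ is large, $Z$ satisfies the hypothesis of Theorem \ref{rigid}.

A fixed shift and its sign can be absorbed into the functions $a_t$ and $b_t$, so they preserve spectral rank. Theorem \ref{rigid}, Lemma \ref{closure} and Theorem \ref{simul} now give
\[\sqrt n/3\le3c+O(c^2)+2c^2(Cc^{10}d^2)^d.\]
For fixed $d$ the right side is $O(c^{10d+2})$. In general $d\le c$ and $c$ is large, so $\sqrt n\le c^{13d+3}\le c^{16d}$.
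\end{Proof}

\begin{Cor}\label{ip}
For $n$ and $d$ as in Theorem \ref{main}, $\ n^{1/(32d)}\le QMA_d(\IP_n)\le\lceil n^{1/d}\rceil$.
\end{Cor}

\begin{Proof}
The lower bound is a special case of the theorem. For the upper bound let $b=\lceil n^{1/d}\rceil$. On level 1 Bob can send $b$ bits of his input. On level $i$ Alice computes an inner product on $b^i$ coordinates from $b$ queries to inner products on $b^{i-1}$ coordinates.
\end{Proof}

\subsection{Majority}

Let $\Maj_n(x,y)=1$ iff $|x\wedge y|>n/2$. This function has PP complexity $O(\log n)$.

\begin{Cor}\label{maj}
For $n$ and $d$ as in Theorem \ref{main}, $QMA_d(\Maj_{2n})\ge n^{1/(32d)}$. Hence none of the communication classes {\rm PP}, $\oplus${\rm P} and {\rm PSPACE} is contained in {\rm QMAH}.
\end{Cor}

\begin{Proof}
For $1\le j\le n$, the predicate $|x\wedge y|\ge j$ on $n$ bits is obtained from $\Maj_{2n}$ by appending $n+1-j$ ones and $j-1$ zeros to both inputs. Binary search with $\lceil\log(n+1)\rceil$ such queries determines $|x\wedge y|$, and hence $\IP_n$. This is an oracle protocol over level $d$ of cost $\max\{QMA_d(\Maj_{2n}),\lceil\log(n+1)\rceil\}$, and Theorem \ref{main} applies. Finally, $\IP$ lies in $\oplus$P and in PSPACE \cite{bfs}.
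\end{Proof}

\subsection{Algebrization}

For an oracle $A$ let $\widetilde A$ consist of the multilinear extensions of $A$, one for each input length and each finite field. The following is an instance of the transfer principle of \cite{aw}. It shows that no algebrizing technique can place PP or $\oplus$P in QMAH.

\begin{Cor}
There is an oracle $A$ such that neither $\mathrm{PP}^A$ nor $\oplus\mathrm{P}^A$ is contained in $\mathrm{QMAH}^{\widetilde A}$.
\end{Cor}

\begin{Proof}
Split the truth table of $A$ on length $m+1$ into halves $x,y$ of length $n=2^m$. The language of all $1^m$ with $\IP_n(x,y)=1$ is in $\oplus\mathrm P^A$, and that of all $1^m$ with $\Maj_n(x,y)=1$ is in $\mathrm{PP}^A$. We diagonalize, for each of the two languages, against every finite tower of polynomial time QMA verifiers in which each verifier queries $\widetilde A$ and the next verifier.

Given a tower of height $d$, choose a large $m$ beyond all lengths fixed so far. On input $1^m$ all its verifiers run in some time $t=\poly(m)$. Fix $A$ on all remaining lengths up to $t$ other than $m+1$. The extension is linear in the truth table, so each of its values is the sum of a share known to Alice and a share known to Bob. A superposition query to $\widetilde A$ can thus be simulated with $\poly(t)$ qubits of communication. Queries to the next verifier have length at most $t$ and serve as the indices $j$.

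The tower therefore becomes a level $d$ protocol of cost $\poly(m)$. By Corollary \ref{ip} or \ref{maj}, there are $x,y$ on which its value is wrong or $*$. Fix $A$ on length $m+1$ accordingly, and continue with the next tower.
\end{Proof}

The simulation uses that a totally mixed state has weight at least $2^{-c}$ on an optimal proof, and that the verifier must reject {\em every} state on a 0-input. The second property fails when the proofs are promised to be unentangled. So our argument gives no lower bound for QMA(2) communication.

\begin{thebibliography}{99}

\bibitem{aik} S.~Aaronson, D.~Ingram, and W.~Kretschmer. The acrobatics of BQP. In {\em Proc.~CCC}, 2022.

\bibitem{aw} S.~Aaronson and A.~Wigderson. Algebrization: a new barrier in complexity theory. {\em ACM Trans.~Comput.~Theory}, 1(1), 2009.

\bibitem{abbs} D.~Aharonov, M.~Ben-Or, F.~Brand\~ao, and O.~Sattath. The pursuit of uniqueness: extending Valiant-Vazirani theorem to the probabilistic and quantum settings. {\em Quantum}, 6, 2022.

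\bibitem{alw} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In {\em Proc.~STOC}, 2017.

\bibitem{ambainis} A.~Ambainis. On physical problems that are slightly more difficult than QMA. In {\em Proc.~CCC}, 2014.

\bibitem{ahhn} A.~Anshu, J.~Haferkamp, Y.~Hwang, and Q.~T.~Nguyen. UniqueQMA vs QMA: oracle separation and eigenstate thermalization hypothesis. Preprint, 2024.

\bibitem{bfs} L.~Babai, P.~Frankl, and J.~Simon. Complexity classes in communication complexity theory. In {\em Proc.~FOCS}, 1986.

\bibitem{bbbv} C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of quantum computing. {\em SIAM J.~Comput.}, 26(5), 1997.

\bibitem{catalytic} H.~Buhrman, R.~Cleve, M.~Kouck\'y, B.~Loff, and F.~Speelman. Computing with a full memory: catalytic space. In {\em Proc.~STOC}, 2014.

\bibitem{cqw} Y.~Cao, H.~Qi, and H.~Wang. Separating PH$^{cc}$ from PSPACE$^{cc}$ via Walsh-Hadamard rigidity. arXiv:2612.21418, 2026.

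\bibitem{dgjsv} I.~Diakonikolas, P.~Gopalan, R.~Jaiswal, R.~Servedio, and E.~Viola. Bounded independence fools halfspaces. {\em SIAM J.~Comput.}, 39(8), 2010.

\bibitem{jl} W.~Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp.~Math.}, 26, 1984.

\bibitem{klauck} H.~Klauck. On Arthur Merlin games in communication complexity. In {\em Proc.~CCC}, 2011.

\bibitem{kt} Kominers and Thaler. Preprint, 2026. Cited here as described in \cite{wunderlich}.

\bibitem{ls} N.~Linial and A.~Shraibman. Lower bounds in communication complexity based on factorization norms. {\em Random Struct.~Algorithms}, 34(3), 2009.

\bibitem{mw} C.~Marriott and J.~Watrous. Quantum Arthur-Merlin games. {\em Comput.~Complexity}, 14(2), 2005.

\bibitem{openai} OpenAI. Euclidean geometry in the asymptotic spectrum of tensors. Preprint, 2026.

\bibitem{rs} R.~Raz and A.~Shpilka. On the power of quantum proofs. In {\em Proc.~CCC}, 2004.

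\bibitem{razborov:circ} A.~Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. {\em Math.~Notes}, 41(4), 1987.

\bibitem{razborov:rigid} A.~Razborov. On rigid matrices. Manuscript (in Russian), 1989.

\bibitem{rsh} A.~Razborov and A.~Sherstov. The sign-rank of AC$^0$. {\em SIAM J.~Comput.}, 39(5), 2010.

\bibitem{smolensky} R.~Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. In {\em Proc.~STOC}, 1987.

\bibitem{vv} L.~Valiant and V.~Vazirani. NP is as easy as detecting unique solutions. {\em Theoret.~Comput.~Sci.}, 47, 1986.

\bibitem{wunderlich} H.~Wunderlich. Inner product is hard for randomized PP protocols. arXiv:2612.35214, 2026.

\end{thebibliography}

\end{document}
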